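\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{mathptmx}

\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}

\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\lin}{span}

\newtheorem{thm}{\bf Theorem}[section]
\newtheorem{lemma}[thm]{\bf Lemma}
\newtheorem{cor}[thm]{\bf Corollary}
\newtheorem{prop}[thm]{\bf Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{\bf Definition}
\newtheorem{rem}[thm]{\bf Remark}
\newtheorem{ex}[thm]{\bf Example}

\numberwithin{equation}{section}

\title[Generic Restrictions and the Gap Conjecture]{Generic Restrictions and the Gap Conjecture for Proper Maps between Balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the gap conjecture of Huang, Ji and Yin: if $kn<N<(k+1)n-k(k+1)/2$, then every rational proper map from the unit ball of $\C^n$ to the unit ball of $\C^N$ takes values in $\C^{kn}$ after an automorphism of the target. We also prove Ebenfelt's sums of squares conjecture, with a bound that is stronger than the conjectured one for large $n$, and D'Angelo's degree conjecture for $N<\lfloor n^2/4\rfloor+n$. All three results come from following a space of polynomials along a generic flag and testing whether its colon space by the last variable depends on the choice of that variable.
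\end{abstract}

\maketitle

\section{Introduction}

Proper holomorphic maps between the unit balls $\B^n\subset\C^n$ and $\B^N\subset\C^N$ are a classical subject of several complex variables. For $n\geq3$ there are whole intervals of target dimensions in which no new rational maps appear. The \emph{gap conjecture} of Huang, Ji and Yin \cite{HJY1,HJY2} predicts all of these intervals. It states that if
\begin{equation}\label{gap}
kn<N<(k+1)n-\frac{k(k+1)}{2}
\end{equation}
for some $k\geq1$, then every rational proper map $\B^n\to\B^N$ is equivalent under automorphisms of the balls to a map $(G,0)$ with $G:\B^n\to\B^{kn}$. Examples in \cite{HJY1} show that there can be no other gaps. The case $k=1$ is due to Webster \cite{WE} and Faran \cite{FA}, see also Huang \cite{HU}. The case $k=2$ was proved by Huang, Ji and Xu \cite{HJX}, and the case $k=3$ by Huang, Ji and Yin \cite{HJY2}. For arbitrary $k$ the best result known to us is that of Gao and Ng \cite{GN1}, who established a gap on the shorter interval $kn+k\leq N\leq(k+1)n-k^2-1$.

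Two further conjectures belong to the same circle of questions. Ebenfelt's \emph{SOS conjecture} \cite{EB}, stated in Corollary \ref{sosconj} below, predicts the possible ranks of a Hermitian sum of squares of the form $A(z,\bar z)\|z\|^2$ on $\C^n$. Ebenfelt showed that it implies the gap conjecture. The case in which $A$ is itself a sum of squares was treated by Grundmeier and Halfpap Kacmarcik \cite{GH}. Shorter gaps were found in \cite{GN2}, and diagonal polynomials in few variables were studied in \cite{BG,WYZ}. D'Angelo's \emph{degree conjecture} says that a rational proper map $\B^n\to\B^N$ with $n\geq3$ has degree at most $(N-1)/(n-1)$. This is known for monomial maps \cite{LP} and for maps of geometric rank one \cite{HJX}, while the general bound in \cite{DL} is quadratic in $N$.

In this paper we prove the gap conjecture and the SOS conjecture in all dimensions, and the degree conjecture for $N<\lfloor n^2/4\rfloor+n$. We obtain more than the two gap statements. There is an explicit number $\beta(n)\sim2n^{3/2}$ such that $A$ is a sum of squares whenever $A\|z\|^2$ is a sum of fewer than $\beta(n)$ squares. The threshold in Ebenfelt's conjecture is asymptotic to $\sqrt2\,n^{3/2}$. A corresponding structure theorem holds for all rational proper maps with $N<\beta(n)$.

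Our approach resembles an idea of R\"omer and Schmitz \cite{RS}. They detect the depth of a graded ideal in its generic tropical variety by passing to generic coordinates and asking whether a reverse lexicographic initial ideal changes when two neighbouring variables are exchanged. We apply a test of this kind to the space spanned by the components of a map. We restrict this space to a member of a generic flag and ask whether its colon space by the last variable changes with that variable. If it does, one of the numerical invariants of the flag has to jump. If it does not, the colon space contains all components of the quotient $A$. Either outcome forces the rank to be large. Generic restrictions and generic initial ideals were brought into this subject in \cite{GLV,GL}. We also use the method of moving a general hyperplane, which goes back to Strano \cite{ST} and Green \cite{GR1,GR2}, and an orthogonality inequality of Gao and Ng \cite{GN1}. We give proofs of these tools in the form in which we need them.

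Section 2 fixes the notation, and Section 3 deals with restrictions of an arbitrary space of polynomials to a generic flag. In Section 4 we carry out the test described above and derive rank bounds which hold in every signature. Positivity enters in Section 5, where the SOS conjecture is proved. The degree bound is the subject of Section 6, and the gap conjecture is settled in Section 7.

\section{Preliminaries}

Let $V$ be a complex vector space of dimension $m\geq2$. We write $\C[V]$ for the ring of polynomial functions on $V$ and $V^*$ for the space of linear forms. Polynomials need not be homogeneous, but subspaces are always linear. Hermitian forms are linear in the first argument. The word \emph{open} refers to the Euclidean topology unless the Zariski topology is named.

A \emph{Hermitian polynomial} on $V$ is a function $A(z,w)$ which is a polynomial in $z$ and $\bar w$ and satisfies $A(z,w)=\overline{A(w,z)}$. It is determined by the values $A(z,z)$. Diagonalizing its matrix of coefficients we can write
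\begin{equation}\label{rep}
A(z,w)=[h(z),h(w)],
\end{equation}
where $[\ ,\ ]$ is a nondegenerate Hermitian form on $\C^q$ and $h:V\to\C^q$ is a polynomial map with linearly independent components. The vectors $h(z)$ span $\C^q$, even if $z$ only runs through a non-empty open set. Hence the components of $h$ are a basis of
$$L(A)=\lin\{A(\cdot,w):w\in V\}\subset\C[V],$$
and here too it suffices to take $w$ in a non-empty open set. The number $q=\dim L(A)$ is the \emph{rank} of $A$. A matrix $(A(z_a,z_b))_{a,b}$ with finitely many $z_a\in V$ is called a \emph{Gram matrix} of $A$.

We call $A$ a \emph{sum of squares} if $A(z,z)=\sum_i|f_i(z)|^2$ for some $f_i\in\C[V]$. This holds if and only if the form in \eqref{rep} is positive definite, or equivalently if all Gram matrices of $A$ are positive semidefinite. In this case $L(A)$ is the span of the $f_i$, so the rank is the least possible number of squares.

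Rational proper maps give rise to Hermitian polynomials as follows. On $\C^{n+1}$ we use the form $\langle z,w\rangle=-z_0\bar w_0+z_1\bar w_1+\cdots+z_n\bar w_n$, and likewise on $\C^{N+1}$. A vector $z$ is \emph{negative} if $\langle z,z\rangle<0$. The ball $\B^n$ is the set of negative lines, and isometries of the form induce automorphisms of the ball. Let $n\geq2$ and let $F=p/g:\B^n\to\B^N$ be a rational proper holomorphic map, written so that $g,p_1,\ldots,p_N$ have no common factor. The \emph{degree} $d$ of $F$ is the largest degree of these polynomials. Homogenizing them to degree $d$ gives a map
$$\Phi=(g,p):\C^{n+1}\longrightarrow\C^{N+1}$$
whose components have no common factor. As $F$ is holomorphic, $g$ has no zero in the ball, so $\Phi$ sends negative vectors to negative vectors. As $F$ is proper, $\langle\Phi(z),\Phi(z)\rangle$ vanishes wherever $\langle z,z\rangle$ does. Therefore
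\begin{equation}\label{quot}
\langle\Phi(z),\Phi(w)\rangle=A(z,w)\langle z,w\rangle
\end{equation}
for a Hermitian polynomial $A\neq0$ of bidegree $(d-1,d-1)$, the \emph{quotient} of $F$. The left side of \eqref{quot} has rank at most $N+1$.

\section{Restrictions to Generic Flags}

In this section $W\subset\C[V]$ is any finite dimensional subspace. We want to compare the numbers of dimensions that $W$ loses in consecutive restrictions to general hyperplanes.

For a subspace $U\subset V$ let $W_U\subset\C[U]$ be the space of restrictions of the elements of $W$. For $U\neq0$ and $0\neq\ell\in U^*$ we set
$$(W_U:\ell)=\{f\in\C[U]:\ell f\in W_U\},\qquad M(U)=\{f\in\C[U]:U^*\cdot f\subset W_U\}.$$
Thus $M(U)$ is the intersection of all the spaces $(W_U:\ell)$. The kernel of the restriction map $W_U\to W_{\ker\ell}$ is $\ell\cdot(W_U:\ell)$, so
\begin{equation}\label{colon}
\dim(W_U:\ell)=\dim W_U-\dim W_{\ker\ell}.
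\end{equation}

\begin{defn}
For $0\leq j\leq m$ let $\delta_j(W)$ be the maximum of $\dim W_U$ over all subspaces $U$ of dimension $j$. For $j\geq1$ let $a_j(W)=\delta_j(W)-\delta_{j-1}(W)$. A complete flag $0=V_0\subset V_1\subset\cdots\subset V_m=V$ is \emph{generic for $W$} if $\dim W_{V_j}=\delta_j(W)$ for all $j$.
\end{defn}

Each of these maxima is attained on a non-empty Zariski-open subset of the Grassmannian. So the generic flags form a non-empty Zariski-open subset of the flag variety.

\begin{rem}
Suppose that $W$ consists of forms of one degree in $x_1,\ldots,x_m$. Taking reverse lexicographic initial spaces commutes with setting the last variables equal to zero. Hence $a_j(W)$ is the number of monomials in the generic initial space of $W$ whose last variable is $x_j$. This connects our invariants with \cite{RS}, where the depth is read from the last variables of the generators of a generic initial ideal. We work with flags in order to include inhomogeneous polynomials.
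\end{rem}

The following lemma is the form of the argument of Strano and Green that we need.

\begin{lemma}\label{move}
Let $0\neq U\subset V$ be a subspace. There is a non-empty Zariski-open set of hyperplanes $H=\ker\ell$ of $U$ with the following property. If $s\geq1$, $f\in\C[U]$ and $\ell^sf\in W_U$, then $\Sym^s(H^*)\cdot f|_H\subset W_H$.
\end{lemma}

\begin{proof}
Let $e$ bound the degrees of the elements of $W$. Only $s\leq e$ and $\deg f\leq e$ have to be considered. For each such $s$ the linear map
$$\C[U]_{\leq e}\longrightarrow\C[U]_{\leq e+s}/W_U,\qquad f\longmapsto\ell^sf,$$
depends polynomially on $\ell$. Choose $\ell\neq0$ such that each of these finitely many maps has the largest possible rank. Then their kernels form holomorphic vector bundles near $\ell$.

Let $\ell^sf\in W_U$ and $y\in U^*$. By the choice of $\ell$ there is a holomorphic family $f_t\in\C[U]_{\leq e}$ with $f_0=f$ and $(\ell+ty)^sf_t\in W_U$ for small $t$. Restriction to $H$ gives $t^s(y^sf_t)|_H\in W_H$. We divide by $t^s$ and let $t$ tend to $0$ to obtain $(y^sf)|_H\in W_H$. The powers $y^s|_H$ span $\Sym^s(H^*)$, which proves the claim.
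\end{proof}

So a colon space by one general linear form restricts into the colon space by all linear forms. Counting dimensions gives the next statement.

\begin{prop}\label{restrict}
Let $1\leq j\leq m-1$ and let $\Omega$ be a non-empty Zariski-open set of flags which are generic for $W$. Then $\Omega$ contains a flag with
$$a_j(W)\geq\dim M(V_j)\geq\min\{a_{j+1}(W),j\}.$$
\end{prop}

\begin{proof}
Take a flag in $\Omega$ and keep its members $V_{j+1},\ldots,V_m$ fixed. The variety of flags of $U=V_{j+1}$ is irreducible. So we can change $V_1,\ldots,V_j$ such that the flag stays in $\Omega$ and $H=V_j=\ker\ell$ has the property of Lemma \ref{move}. The first inequality follows from \eqref{colon}, applied to $V_{j-1}\subset V_j$.

The space $(W_U:\ell)$ has dimension $a_{j+1}(W)$. By Lemma \ref{move} with $s=1$, restriction to $H$ maps it into $M(H)$. If this map is injective, then $\dim M(H)\geq a_{j+1}(W)$. Otherwise $W_U$ contains an element $\ell^sf$ with $s\geq2$ and $f|_H\neq0$. Lemma \ref{move} then shows that $\Sym^{s-1}(H^*)\cdot f|_H\subset M(H)$, and so $\dim M(H)\geq j$.
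\end{proof}

\begin{cor}\label{growth}
For $0\leq i\leq j\leq m$ we have $\delta_j(W)\geq\min\{\delta_i(W)+j-i,\ \dim W\}$.
\end{cor}

\begin{proof}
This is clear if $a_t(W)\geq1$ for all $i<t\leq j$. If $a_t(W)=0$ for such a $t$, then $a_{t+1}(W)=\cdots=a_m(W)=0$ by Proposition \ref{restrict}, and $\delta_j(W)=\dim W$.
\end{proof}

\section{Ranks of Multiples of a Hermitian Form}

We now fix a nondegenerate Hermitian form $\langle\ ,\ \rangle$ of any signature on $V$ and a Hermitian polynomial $A\neq0$. Our goal is a lower bound for the rank of
$$P(z,w)=A(z,w)\langle z,w\rangle$$
in terms of the rank of $A$. For the rest of the paper we use the notation
$$Q=L(A),\quad W=L(P),\quad q=\rank A,\quad q_j=\delta_j(Q),\quad a_j=a_j(W).$$
The spaces $M(U)$ are formed with respect to $W$. All elements of $W$ vanish at the origin, so $\delta_j(W)=a_1+\cdots+a_j$ and $\rank P=a_1+\cdots+a_m$. By Corollary \ref{growth} we have $q_j\geq\min\{j,q\}$.

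The second inequality of the next lemma is the orthogonality argument of \cite{GN1}.

\begin{lemma}\label{orth}
We have $a_m\geq1$, and $\delta_j(W)+\delta_{m-j}(W)\leq\rank P$ for $0\leq j\leq m$.
\end{lemma}

\begin{proof}
For $w$ in a dense open set the polynomial $P(\cdot,w)\in W$ is non-zero and $\dim W_{w^\perp}=\delta_{m-1}(W)$. Since $P(\cdot,w)$ vanishes on $w^\perp$, we get $a_m\geq1$.

Write $P(z,w)=[f(z),f(w)]$ as in \eqref{rep}. For a subspace $U$ the span of $f(U)$ has dimension $\dim W_U$. The map $U\mapsto U^\perp$ is a homeomorphism of Grassmannians. So there is a $j$-dimensional $U$ with $\dim W_U=\delta_j(W)$ and $\dim W_{U^\perp}=\delta_{m-j}(W)$. The spans of $f(U)$ and $f(U^\perp)$ are orthogonal with respect to a nondegenerate form on a space of dimension $\rank P$. This gives the inequality.
\end{proof}

We come to the central step. The two alternatives below arise from asking whether $(W_{V_j}:\ell)$ varies with a general linear form $\ell$.

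\begin{prop}\label{alt}
For every $1\leq j\leq m-1$ at least one of the following holds:
\begin{enumerate}
\item $a_j\geq\min\{a_{j+1},j\}+1$.
\item $a_i\geq q_i$ for all $1\leq i\leq j$.
\end{enumerate}
In particular,
\begin{equation}\label{rec}
a_j\geq\min\{a_{j+1}+1,\ j+1,\ q_j\}.
\end{equation}
\end{prop}

\begin{proof}
Apply Proposition \ref{restrict} to the set of flags which are generic for both $W$ and $Q$, and put $U=V_j$. If $a_j>\dim M(U)$, then (1) holds. So assume that $a_j=\dim M(U)$.

Let $\Lambda$ be the non-empty Zariski-open set of all $0\neq\ell\in U^*$ with $\dim W_{\ker\ell}=\delta_{j-1}(W)$. For $\ell\in\Lambda$ the space $(W_U:\ell)$ contains $M(U)$ and has dimension $a_j$ by \eqref{colon}. Hence
$$(W_U:\ell)=M(U)\quad\text{for all }\ell\in\Lambda.$$
The map $w\mapsto\ell_w=\langle\cdot,w\rangle|_U$ from $V$ to $U^*$ is continuous and surjective. So $\ell_w\in\Lambda$ for all $w$ in a non-empty open set. For these $w$ the relation
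$$\ell_w\cdot A(\cdot,w)|_U=P(\cdot,w)|_U\in W_U$$
shows that $A(\cdot,w)|_U\in M(U)$. These polynomials span $Q_U$, so $U^*\cdot Q_U\subset W_U$. Restricting further we get $V_i^*\cdot Q_{V_i}\subset W_{V_i}$ for $1\leq i\leq j$. Now \eqref{colon} gives $a_i\geq\dim Q_{V_i}=q_i$, which is (2).
\end{proof}

It remains to iterate \eqref{rec}. For integers $m\geq4$ and $r\geq3$ we define
$$\beta(m,r)=2+\sum_{j=2}^{m-1}\min\{j+1,\ m+2-j,\ r\}.$$

\begin{thm}\label{rank}
With the notation above we have:
\begin{enumerate}
\item $\rank P\geq\sum_{j=1}^m\min\{j,\ m+1-j,\ q\}$.
\item If $m\geq4$ and $q_2\geq3$, then $\rank P\geq\beta(m,q)$.
\end{enumerate}
\end{thm}

\begin{proof}
We know that $a_m\geq1$ and $q_j\geq\min\{j,q\}$. Descending induction with \eqref{rec} gives
\begin{equation}\label{first}
a_j\geq\min\{j,\ m+1-j,\ q\}\quad\text{for }1\leq j\leq m,
\end{equation}
and (1) follows.

Now let $m\geq4$ and $q_2\geq3$. Then $q\geq3$, and Corollary \ref{growth} yields $q_j\geq\min\{j+1,q\}$ for $j\geq2$. So \eqref{rec} implies
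\begin{equation}\label{second}
a_j\geq\min\{a_{j+1}+1,\ j+1,\ q\}\quad\text{for }2\leq j\leq m-1.
\end{equation}
By \eqref{first} we have $a_1\geq1$ and $a_3\geq2$, and so $a_2\geq3$ by \eqref{second}. Lemma \ref{orth} gives
$$a_{m-1}+a_m=\rank P-\delta_{m-2}(W)\geq\delta_2(W)\geq4.$$
If $a_m=1$, this shows $a_{m-1}\geq3$. If $a_m\geq2$, the same bound follows from \eqref{second}. Starting from $a_{m-1}\geq3$, descending induction with \eqref{second} gives $a_j\geq\min\{j+1,m+2-j,q\}$ for $2\leq j\leq m-1$. Together with $a_1,a_m\geq1$ this proves (2).
\end{proof}

\section{Sums of Squares}

In this section $V=\C^n$ with $n\geq2$ carries the standard positive definite form, so that $P(z,z)=A(z,z)\|z\|^2$. We show that if $P$ is a sum of few squares, then $A$ is a sum of squares. First we recover the bounds of \cite{GH} for the case that $A$ is known to be one.

\begin{prop}\label{psd}
If $A$ is a sum of squares, then
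$$\sum_{j=1}^n\min\{j,q\}\leq\rank P\leq qn.$$
For $q\leq n$ the left side equals $qn-q(q-1)/2$.
\end{prop}

\begin{proof}
If $A(z,z)=\|h(z)\|^2$, then $P(z,z)=\|h(z)\otimes z\|^2$. Hence $W$ is spanned by the products of elements of $Q$ with linear forms. This gives the upper bound. It also gives $Q_U\subset M(U)$ for all $U\neq0$, and so $a_j\geq q_j\geq\min\{j,q\}$.
\end{proof}

In the remaining case we have to verify the hypothesis of Theorem \ref{rank}(2) and to bound $q$ from below. Both are done with a linear space of matrices built from $A$.

\begin{prop}\label{indef}
Suppose that $P$ is a sum of squares and $A$ is not. Then $q^2\geq4n$ and $q_2\geq3$.
\end{prop}

\begin{proof}
Write $A$ as in \eqref{rep} and let $T\subset\C^q\otimes V$ be the span of the vectors $h(z)\otimes z$ for $z\in V$. For $u\in\C^q$ consider the linear map
$$B_u:V\longrightarrow(\C^q\otimes V)/T,\qquad v\longmapsto u\otimes v+T.$$
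It depends linearly on $u$. The tensor product of $[\ ,\ ]$ and $\langle\ ,\ \rangle$ takes the value $P(z,w)$ on the pair $h(z)\otimes z$, $h(w)\otimes w$. So it is positive semidefinite on $T$. Since $A$ is not a sum of squares, there is a $u_0$ with $[u_0,u_0]<0$. The tensor product form is negative definite on $u_0\otimes V$, so this space meets $T$ only in $0$. Thus
$$\rank B_{u_0}=n.$$

Let $X\subset\C^q$ be the Zariski closure of $\{c\,h(z):c\in\C,\ z\in V\}$. It is an irreducible cone which spans $\C^q$. Let $\kappa+1$ be its dimension. We claim that
\begin{equation}\label{small}
\rank B_u\leq\min\{\kappa,n-1\}\quad\text{for all }u\in X.
\end{equation}
The condition is closed and invariant under scaling. So we may assume that $u=h(z)\neq0$ with $z\neq0$. Then $z\in\ker B_u$, which gives the bound $n-1$. The differential of $(c,z)\mapsto c\,h(z)$ has rank at most $\dim X$ at every point. Hence the vectors $v\in V$ whose directional derivative $\partial_vh(z)$ lies in $\C\,h(z)$ form a subspace of codimension at most $\kappa$. Differentiating $h(z)\otimes z\in T$ we find
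$$\partial_vh(z)\otimes z+h(z)\otimes v\in T.$$
For $v$ in that subspace the first summand lies in $T$, and so $v\in\ker B_u$. This proves \eqref{small}. In particular $u_0\notin X$, so $X\neq\C^q$ and $q\geq2$.

Let $X_s$ be the Zariski closure of the set of sums of $s$ elements of $X$. These are irreducible cones with $X_s\subset X_{s+1}$. If $X_s=X_{s+1}$, then $X_s$ is stable under adding elements of $X$, and so $X_s=\C^q$. Hence the dimensions increase strictly until they reach $q$, and $X_{q-\kappa}=\C^q$. By \eqref{small} we have $\rank B_u\leq s\kappa$ for $u\in X_s$. For $u=u_0$ this gives
$$n\leq\kappa(q-\kappa)\leq q^2/4.$$

Finally assume that $q_2\leq2$. Let $z,z'$ be points such that $h(z)$ and $h(z')$ are linearly independent, and let $U$ be a $2$-dimensional subspace containing them. Then $h(U)$ lies in the plane spanned by $h(z)$ and $h(z')$. The Zariski closure of $\C\cdot h(U)$ is an irreducible cone in this plane containing two different lines, so it is the whole plane. Thus the plane lies in $X$. Since $q\geq2$, such pairs $(z,z')$ are dense in $V\times V$. It follows that $X_2=X$ and so $X=\C^q$, a contradiction.
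\end{proof}

For $n\geq4$ we now set
$$\beta(n)=\beta(n,\lceil2\sqrt n\,\rceil).$$
The first values are $\beta(4)=8$, $\beta(5)=12$, $\beta(6)=16$ and $\beta(7)=21$. If $r\geq3$ and $2r\leq n+4$, the summands of $\beta(n,r)$ which are smaller than $r$ are $3,\ldots,r-1$, each occurring twice. Therefore
\begin{equation}\label{closed}
\beta(n,r)=2+(n-2)r-(r-2)(r-3)=rn-r^2+3r-4.
\end{equation}
In particular $\beta(n)=2n^{3/2}+O(n)$. The following lemma compares $\beta(n)$ with the conjectured gaps.

\begin{lemma}\label{numbers}
Let $n\geq4$, $k\geq1$ and $\tau=k(k+1)/2<n$. Then
$$\beta(n)\geq(k+1)n-\tau+(n-\tau-2).$$
\end{lemma}

\begin{proof}
We have $4n\geq2k^2+2k+4>(k+1)^2$, so $\lceil2\sqrt n\,\rceil\geq k+2$. Moreover $n\geq\tau+1\geq2k$, because $(k-1)(k-2)\geq0$. So \eqref{closed} applies to $r=k+2$, and
$$\beta(n)\geq\beta(n,k+2)=(k+2)n-k^2-k-2=(k+2)n-2\tau-2.\qedhere$$
\end{proof}

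\begin{thm}\label{sos}
Let $n\geq4$ and let $A$ be a Hermitian polynomial on $\C^n$. If $A\|z\|^2$ is a sum of squares of rank less than $\beta(n)$, then $A$ is a sum of squares of rank less than $n$.
\end{thm}

\begin{proof}
We may assume that $A\neq0$. If $A$ were not a sum of squares, Proposition \ref{indef} and Theorem \ref{rank}(2) would give $\rank P\geq\beta(n,q)\geq\beta(n)$. So $A$ is a sum of squares. If $q\geq n$, then $\rank P\geq n(n+1)/2$ by Proposition \ref{psd}. This is impossible, since $\beta(n)\leq2+\sum_{j=2}^{n-1}(j+1)=n(n+1)/2-1$.
\end{proof}

This implies Ebenfelt's conjecture.

\begin{cor}\label{sosconj}
Let $n\geq2$ and let $k_0$ be the largest integer with $k_0(k_0+1)/2<n$. Let $A$ be a Hermitian polynomial on $\C^n$ such that $A\|z\|^2$ is a sum of squares of rank $\rho$. Then either
$$\rho\geq(k_0+1)n-\frac{k_0(k_0+1)}{2}-1,$$
or $A$ is a sum of squares of rank $q\leq k_0$ and
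$$qn-\frac{q(q-1)}{2}\leq\rho\leq qn.$$
\end{cor}

\begin{proof}
The case $A=0$ is trivial. If $A\neq0$ is a sum of squares, the claim follows from Proposition \ref{psd}, as $k_0+1\leq n$. Suppose that $A$ is not a sum of squares. For $n\geq4$ we have $\rho\geq\beta(n)$ by Theorem \ref{sos}, and Lemma \ref{numbers} with $k=k_0$ gives the first alternative. For $n=2$ and $n=3$ the first alternative reads $\rho\geq2$ and $\rho\geq4$ respectively. These bounds follow from Theorem \ref{rank}(1), since $q\geq3$ by Proposition \ref{indef}.
\end{proof}

\begin{ex}
On $\C^4$ let $x=|z_1|^2+|z_2|^2$ and $y=|z_3|^2+|z_4|^2$. The polynomial $A=x^2-xy+y^2$ is not a sum of squares, because $|z_1z_3|^2$ has a negative coefficient. But $A\|z\|^2=x^3+y^3$ is a sum of squares of rank $8=\beta(4)$. So Theorem \ref{sos} is sharp for $n=4$. We do not know the best possible bound for large $n$.
\end{ex}

\section{Degrees of Rational Proper Maps}

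From now on $F:\B^n\to\B^N$ is a rational proper map of degree $d$ with $n\geq2$. We apply Section 4 to $V=\C^{n+1}$ and the quotient $A$ of $F$. So $m=n+1$ and $\rank P\leq N+1$. The degree enters through the following lemma. Its proof is the classical realization argument for bounded holomorphic functions on the disc, see \cite{AM}.

\begin{lemma}\label{pick}
We have $q_2\geq d$.
\end{lemma}

\begin{proof}
The zero set of $\Phi$ has codimension at least $2$, so a general $2$-dimensional subspace meets it only in $0$. The subspaces of signature $(1,1)$ form a non-empty open set. Choose a subspace $U$ with both properties, and coordinates $(s,t)$ on $U$ with $\langle z,z\rangle=|t|^2-|s|^2$. In this proof we write $\Phi|_U=(g,p)$. These are binary forms of degree $d$ without a common factor.

For $|t|<1$ the vector $\Phi(1,t)$ is negative. So $f(t)=p(1,t)/g(1,t)$ maps the unit disc holomorphically into $\B^N$. Multiplication by the row vector $f$ is then a contraction $(H^2)^N\to H^2$ of Hardy spaces. Applying its adjoint to the Szeg\H{o} kernel shows that the Pick kernel
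$$\frac{1-\sum_if_i(t)\overline{f_i(t')}}{1-t\overline{t'}}=\frac{A((1,t),(1,t'))}{g(1,t)\overline{g(1,t')}}$$
is positive semidefinite on the disc. As $A$ is bihomogeneous, its restriction to $U$ is a sum of squares $\|\eta\|^2$. Here $\eta$ is a column of $r$ binary forms of degree $d-1$, where $1\leq r\leq\dim Q_U\leq q_2$.

Now \eqref{quot} reads $\|p\|^2+\|s\eta\|^2=|g|^2+\|t\eta\|^2$. By polarization the assignment $(g,t\eta)(z)\mapsto(p,s\eta)(z)$ preserves inner products, so it extends to a linear map. Thus there are constant vectors $b,b'$ and constant matrices $C,C'$ with
$$s\eta=gb+tC\eta,\qquad p=gb'+tC'\eta.$$
The determinant $D=\det(sI-tC)$ is a non-zero form of degree $r$. The first equation gives $D\eta=g\adj(sI-tC)b$. By the second equation $g$ divides every component of $D\cdot(g,p)$. The greatest common divisor of these components is $D$. Hence $g$ divides $D$, and $d\leq r\leq q_2$.
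\end{proof}

\begin{thm}\label{degree}
Let $n\geq2$ and let $F:\B^n\to\B^N$ be a rational proper map of degree $d$. Then
$$N\geq\min\left\{d(n-1)+1,\ \lfloor n^2/4\rfloor+n\right\}.$$
In particular, $d\leq(N-1)/(n-1)$ holds if $N<\lfloor n^2/4\rfloor+n$, and it holds for all $N$ if $n\geq4d-5$.
\end{thm}

\begin{proof}
Let $c=\lceil m/2\rceil$. Suppose first that alternative (2) of Proposition \ref{alt} holds for some $j$ with $c\leq j\leq m-1$. By Lemma \ref{pick} we then have
$$\delta_i(W)\geq q_1+\cdots+q_i\geq1+(i-1)d\quad\text{for }1\leq i\leq c.$$
Since $1\leq m-c\leq c$, Lemma \ref{orth} gives
$$N+1\geq\delta_c(W)+\delta_{m-c}(W)\geq2+(m-2)d=2+(n-1)d.$$

Otherwise alternative (1) holds for all $c\leq j\leq m-1$. We have $m-j\leq j$ in this range, and $a_m\geq1$. Descending induction gives $a_j\geq m+1-j$ for $c\leq j\leq m$. In particular $a_c\geq c$, and then $a_j\geq j$ for all $j\leq c$ by Proposition \ref{restrict}. Hence
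$$N+1\geq\sum_{j=1}^m\min\{j,m+1-j\}=\lfloor(n+2)^2/4\rfloor=\lfloor n^2/4\rfloor+n+1.$$

For the last assertion note that $n\geq4d-5$ implies $(d-1)(n-1)\leq(n^2-1)/4$. So in this case the minimum is $d(n-1)+1$.
\end{proof}

\begin{ex}
Start with the identity of $\B^n$ and repeat the following step $d-1$ times: replace a component $f$ of highest degree by the $n$ components $z_1f,\ldots,z_nf$. The result is a generalized Whitney map of degree $d$ with $N=d(n-1)+1$. So the degree bound of Theorem \ref{degree} is attained. Our argument does not decide the degree conjecture outside the stated range.
\end{ex}

\section{Gaps in the Target Dimension}

It remains to transfer Theorem \ref{sos} to the ball, which we do by restricting to positive definite hyperplanes. Let $E\subset\C^{N+1}$ be the span of the image of $\Phi$. It contains a negative vector, so it has signature $(N_0,1)$ for some $N_0\leq N$. We call $N_0$ the \emph{embedding dimension} of $F$. By Witt's theorem an isometry of $\C^{N+1}$ moves $E$ to the span of the first $N_0+1$ coordinate vectors. So after an automorphism of $\B^N$ we have $F=(G,0)$ with a rational proper map $G:\B^n\to\B^{N_0}$.

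\begin{lemma}\label{hyper}
Let $H\subset\C^{n+1}$ be a hyperplane on which $\langle\ ,\ \rangle$ is positive definite. Then the restriction of $P$ to $H$ is a sum of squares of rank at most $N_0$.
\end{lemma}

\begin{proof}
We have $H=e^\perp$ for a negative vector $e$. Then $\Phi(e)$ is negative, and \eqref{quot} shows that $\Phi(H)\subset E\cap\Phi(e)^\perp$. This space is positive definite of dimension $N_0$.
\end{proof}

\begin{thm}\label{structure}
Let $n\geq4$ and let $F:\B^n\to\B^N$ be a rational proper map of embedding dimension $N_0<\beta(n)$. Then the quotient $A$ of $F$ is a sum of squares. Its rank $q$ satisfies $1\leq q<n$ and
$$qn-\frac{q(q-1)}{2}\leq N_0\leq qn.$$
\end{thm}

\begin{proof}
Let $r=\min\{q,n\}$. By \eqref{rep} the determinant of the $r\times r$ matrix $(A(v_a,w_b))$ is a non-zero polynomial in $v_1,\ldots,v_r$ and $\bar w_1,\ldots,\bar w_r$. Such a polynomial cannot vanish on a non-empty open subset of the diagonal $w_a=v_a$. Let $e_0,\ldots,e_n$ be the standard basis of $\C^{n+1}$. We can therefore choose $v_1,\ldots,v_r$ arbitrarily close to $e_1,\ldots,e_r$ such that the Gram matrix $\Gamma=(A(v_a,v_b))$ is invertible. If they are close enough, then $v_1,\ldots,v_r,e_{r+1},\ldots,e_n$ span a positive definite hyperplane $H$.

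By Lemma \ref{hyper} and Theorem \ref{sos} the restriction $A|_H$ is a sum of squares of rank less than $n$. Since $\Gamma$ is an invertible Gram matrix of $A|_H$, it is positive definite and $r\leq\rank A|_H<n$. It follows that $r=q=\rank A|_H$. Then $h(v_1),\ldots,h(v_q)$ is a basis of $\C^q$ in which the form of \eqref{rep} has the matrix $\Gamma$. So $A$ is a sum of squares.

The lower bound for $N_0$ follows from Lemma \ref{hyper} and Proposition \ref{psd}, applied to $A|_H$. For the upper bound write $A(z,z)=\sum_{a=1}^q|h_a(z)|^2$. Then
$$\langle\Phi(z),\Phi(z)\rangle=\sum_{a=1}^q\sum_{i=1}^n|z_ih_a(z)|^2-\sum_{a=1}^q|z_0h_a(z)|^2.$$
So every Gram matrix of $P$ has at most $qn$ positive eigenvalues. The Gram matrix at points whose images under $\Phi$ form a basis of $E$ has $N_0$ positive eigenvalues. Hence $N_0\leq qn$.
\end{proof}

We can now prove the conjecture of Huang, Ji and Yin.

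\begin{thm}\label{main}
Let $n\geq2$, $k\geq1$ and
$$kn<N<(k+1)n-\frac{k(k+1)}{2}.$$
Then every rational proper map $F:\B^n\to\B^N$ has, after composition with an automorphism of $\B^N$, the form $(G,0)$ with a rational proper map $G:\B^n\to\B^{kn}$.
\end{thm}

\begin{proof}
We have to show that $N_0\leq kn$. Put $\tau=k(k+1)/2$. Since the interval contains the integer $N$, we have $n\geq\tau+2\geq3$.

If $n=3$, then $k=1$ and $N=4$. Theorem \ref{degree} gives $4\geq\min\{2d+1,5\}$, so $d=1$. Thus $\Phi$ is linear and $N_0\leq3$.

Let $n\geq4$. Lemma \ref{numbers} shows that $N_0\leq N<(k+1)n-\tau\leq\beta(n)$. By Theorem \ref{structure} the rank $q$ of the quotient satisfies $q<n$ and
$$qn-\frac{q(q-1)}{2}\leq N_0<(k+1)n-\frac{(k+1)k}{2}.$$
The function $x\mapsto xn-x(x-1)/2$ is increasing for $0\leq x\leq n$. So $q\leq k$, and Theorem \ref{structure} gives $N_0\leq qn\leq kn$.
\end{proof}

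\end{document}
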